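\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Stability of the Pr\'ekopa--Leindler and Brunn--Minkowski inequalities with polynomial dependence on the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Pr\'ekopa--Leindler and Brunn--Minkowski inequalities are stable, for arbitrary Borel functions and sets, with constants polynomial in the dimension. In $\R^n$, a deficit of order $(\varepsilon/n)^{C}$, with $C$ absolute, forces the functions to be $\varepsilon$-close in $L^1$ to translates of one log-concave density. The main tool is the pointwise Pr\'ekopa--Leindler inequality. We apply it to solutions of the K\"ahler--Einstein equation on the faces of a log-concave projection.
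\end{abstract}

\section{Introduction}

Fix $\lambda\in(0,1)$. According to the Pr\'ekopa--Leindler inequality, if $f,g$ are probability densities on $\R^n$ and
\begin{equation}\label{PL}
h(\lambda x+(1-\lambda)y)\ge f(x)^\lambda g(y)^{1-\lambda}\qquad\text{for all }x,y\in\R^n,
\end{equation}
then $\int h\ge1$. For indicator functions this is the Brunn--Minkowski inequality. Equality holds only for translates of one log-concave density. The stability problem is to bound the distance to this situation when $\int h\le1+\delta$.

For convex bodies, bounds polynomial in $n$ were proved by Figalli, Maggi and Pratelli \cite{FMP} and improved in \cite{Segal,KM}. The role of the dimension for convex bodies is also the subject of \cite{EK,Har}.

Without convexity much less is known about the dimension. Christ \cite{Christ} proved qualitative stability for sets. Figalli and Jerison \cite{FJ} obtained a power of $\delta$ with an exponent depending on $n$, and B\"or\"oczky, Figalli and Ramos \cite{BFR} did the same for functions. For two equal sets \cite{HST} and for log-concave functions \cite{BD} there are estimates with constants of size $n^{O(n)}$. Finally, Figalli, van Hintum and Tiba \cite{FHT1,FHT2} found the optimal rate $C(n,\lambda)\sqrt\delta$ in every fixed dimension. To our knowledge, no estimate polynomial in $n$ has been available for general sets, even if the two sets coincide.

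This leaves the following question. Must $\delta$ be exponentially small in $n$ before near equality forces near convexity, or is a polynomially small $\delta$ enough? If closeness is measured by the volume of the convex hull, exponential smallness is necessary (Remark \ref{examples}). We show that for the symmetric difference, and for the $L^1$ distance between functions, polynomial smallness is enough.

Kolesnikov and Werner \cite{KW} observed that the transportation proof of McCann \cite{McCann} and Barthe \cite{Barthe}, started from the Wasserstein barycenter \cite{AC}, gives a pointwise form of the Pr\'ekopa--Leindler inequality. We use a similar pointwise estimate with two other starting measures. The first is the distribution of the gradient of a convex function. The second solves the K\"ahler--Einstein equation, which arises in \cite{KW} in the study of maximizers of the Blaschke--Santal\'o functional.

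\subsection{The main results}

All functions are Borel and nonnegative whenever they appear in (\ref{PL}). For $\delta>0$, we call $(f,g,h)$ a \emph{$\delta$-triple} if $f,g$ are probability densities, (\ref{PL}) holds, and $\int h\le1+\delta$. The letter $C$ denotes constants that depend only on $\lambda$, and \textbf{never on $n$}. We write $B$ for the closed Euclidean unit ball and $W_1$ for the $L^1$ Kantorovich distance.

Our main result is proved in Section \ref{two}.

\medskip\noindent
\textbf{Theorem \ref{main}.} \emph{Let $(f,g,h)$ be a $\delta$-triple on $\R^n$, $0<\delta\le1$. There are a log-concave probability density $\ell$ and $a,a'\in\R^n$ with $\lambda a+(1-\lambda)a'=0$ such that
$$
\|f-\ell(\cdot-a)\|_1+\|g-\ell(\cdot-a')\|_1+\|h-\ell\|_1\le C\,n\,\delta^{1/1500}.
$$}

The exponent is far from the optimal value $1/2$, so the theorem does not contain the result of \cite{FHT2}. We use that result in dimensions one and two.

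Sections \ref{facts}--\ref{one} treat a single smooth density $e^{-U}$. Section \ref{facts} contains the pointwise inequality. In Section \ref{faces} we deduce from it that Lebesgue measure has log-concave conditional measures on the faces $\{\nabla G=p\}$ of a convex function $G$. In Section \ref{projection} we let $e^{-G}$ be the best log-concave approximation of the density. If $b$ is the barycenter of the face containing $x$, we show that $\la x-b,\nabla U(x)\ra$ has nonpositive average. In Section \ref{one} we prove that a small deficit makes this average almost nonnegative. After a slight strongly convex perturbation of $U$, the two estimates force the faces to be small, and then $e^{-U}$ is close to $e^{-G}$.

In Section \ref{sets} we extend the theorem to many functions and obtain the following statement for sets.

\medskip\noindent
\textbf{Corollary \ref{BM}.} \emph{Let $A,A'\subset\R^n$ be Borel sets with $|A|=|A'|=1$ and $|\lambda A+(1-\lambda)A'|\le1+\delta$, $0<\delta\le1$. There are a convex set $K$ and $a,a'\in\R^n$ such that
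$$
|A\triangle(K+a)|+|A'\triangle(K+a')|\le C\,n\,\delta^{1/1500}.
$$}

A pair of boxes shows that accuracy $\varepsilon$ requires $\delta=O(\varepsilon^2/n)$. The stability threshold is therefore polynomial in $\varepsilon/n$ from both sides.

\section{The pointwise inequality and facts about triples}\label{facts}

\begin{proposition}[Pointwise Pr\'ekopa--Leindler inequality]\label{ppl}
Let $\theta\in(0,1)$. For $i=0,1$, let $\varphi_i$ be a finite convex function whose gradient pushes a probability density $\pi_i$ forward to a probability density $f_i$. Let $w,h\ge0$ be Borel functions with
$$
w(x,y)f_0(x)^\theta f_1(y)^{1-\theta}\le h(\theta x+(1-\theta)y)\qquad\text{for all }x,y.
$$
Then
$$
\int w(\nabla\varphi_0,\nabla\varphi_1)\,\pi_0^\theta\pi_1^{1-\theta}\le\int h.
$$
\end{proposition}

\begin{proof}
Let $D_a^2$ denote the absolutely continuous part of the Hessian. By McCann's theorem (\cite{McCann}, \cite[Theorem 4.8]{Villani}), $\pi_i=f_i(\nabla\varphi_i)\det D_a^2\varphi_i$ almost everywhere on $\{\pi_i>0\}$. Put $\varphi=\theta\varphi_0+(1-\theta)\varphi_1$. Concavity of $\log\det$ gives, almost everywhere,
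$$
w(\nabla\varphi_0,\nabla\varphi_1)\,\pi_0^\theta\pi_1^{1-\theta}\le h(\nabla\varphi)\det D_a^2\varphi .
$$
By the change of variables formula for gradients of convex functions \cite{McCann}, the right-hand side has integral at most $\int h$.
\end{proof}

\begin{remark}\label{bounded}
Suppose $\pi_0=\pi_1$ and the hypothesis holds with $w=1$. Multiplying both sides of the hypothesis by $1_E(\theta x+(1-\theta)y)$, for Borel sets $E$, we see that the image of $\pi_0$ under $\nabla\varphi$ has density at most $h$. When $\pi_0$ is the barycenter, this is \cite[Theorem 6.1]{KW} for two functions. In particular, the image has density at most $(\sup f_0)^\theta(\sup f_1)^{1-\theta}$.
\end{remark}

Two operations turn a $\delta$-triple into a $\delta$-triple. One is taking marginals on a subspace. The other is convolving all three functions with the same log-concave probability density, in all or in some of the variables. Both facts follow from the Pr\'ekopa--Leindler inequality in the variables of integration. We allow $h=+\infty$ on a null set, and we redefine $f,g$ as zero where they are infinite.

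We will use the following two known results.

\begin{theorem}[\cite{FHT2}, dimensions one and two]\label{low}
There is $C_0=C_0(\lambda)\ge1$ such that for every $\delta$-triple on $\R$ or $\R^2$ there are a log-concave probability density $\ell$ and vectors $a,a'$ with
$$
\|f-\ell(\cdot-a)\|_1+\|g-\ell(\cdot-a')\|_1\le C_0\sqrt\delta .
$$
\end{theorem}

Infinite values of $h$ cause no difficulty here, since all three functions can be truncated at a large level.

\begin{theorem}[{\cite[Theorem 1.1]{BB}}, see also \cite{CK}]\label{KE}
Let $\nu$ be a smooth positive probability density on a convex body, with barycenter $b$. There is a smooth convex function $\varphi$ on $\R^n$ such that $b+\nabla\varphi$ is a diffeomorphism onto the interior of the body and
$$
\nu(b+\nabla\varphi)\det D^2\varphi=e^{-\varphi}.
$$
\end{theorem}

This is the K\"ahler--Einstein equation. The density $\nu$ need not be log-concave.

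\section{Conditional measures on the faces of a convex function}\label{faces}

Let $G$ be a finite convex function on $\R^n$. Its \emph{face} with slope $p$ is the closed convex set $\{x:p\in\partial G(x)\}$. Let $\rho$ be the image under $\nabla G$ of Lebesgue measure on $B$. We disintegrate
$$
1_B\,dx=\int m_p\,d\rho(p),
$$
where $m_p$ is a probability measure concentrated on $B\cap\{\nabla G=p\}$. This disintegration was studied by Caravenna and Daneri \cite{CD}. The next statement is analogous to results of Klartag \cite{Kneedle} and Ciosmak \cite{Ciosmak} on the leaves of Lipschitz maps.

\begin{proposition}\label{conditional}
For $\rho$-almost every $p$, the measure $m_p$ is log-concave.
\end{proposition}

\begin{proof}
Fix rational numbers $\theta\in(0,1)$ and $a_0,a_1>0$, and finite unions $A_0,A_1$ of closed rational cubes. Put $A=\theta A_0+(1-\theta)A_1$, $a=a_0^\theta a_1^{1-\theta}$ and
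$$
E=\{p:\ m_p(A_0)>a_0,\ m_p(A_1)>a_1,\ m_p(A)<a\}.
$$
Suppose that $\rho(E)>0$. The functions
$$
f_i(x)=\frac{1_{A_i\cap B}(x)\,1_E(\nabla G(x))}{\rho(E)\,m_{\nabla G(x)}(A_i)}\le\frac1{a_i\rho(E)}
$$
are probability densities. The map $\nabla G$ pushes both forward to $\rho_E=\rho|_E/\rho(E)$.

Choose probability densities $\pi_j$, supported in a fixed ball, that converge weakly to $\rho_E$. Let $T_i^j$ be the optimal transportation mapping from $\pi_j$ to $f_i$ for the quadratic cost. Along a subsequence, the law of $(z,T_0^j(z),T_1^j(z))$ under $\pi_j$ converges to the law of a random vector $(P,X_0,X_1)$. Optimality passes to the limit, so $(P,X_i)$ is an optimal coupling of $\rho_E$ and $f_i$. By uniqueness in Brenier's theorem, $P=\nabla G(X_i)$ almost surely.

Let $Z=\theta X_0+(1-\theta)X_1$. Then $Z\in A\cap B$, and $P\in\partial G(Z)$ because faces are convex. The density bound in Remark \ref{bounded} is preserved by weak limits, so $Z$ has density at most $1/(a\rho(E))$. In particular, $\nabla G(Z)$ exists and equals $P\in E$ almost surely. Hence
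$$
1\le\frac{|A\cap B\cap\{\nabla G\in E\}|}{a\rho(E)}=\frac1{a\rho(E)}\int_E m_p(A)\,d\rho<1,
$$
a contradiction.

There are countably many choices of the data. Thus, for almost every $p$, the inequality $m_p(A)\ge m_p(A_0)^\theta m_p(A_1)^{1-\theta}$ holds for all of them. Approximation from outside extends it to all compact $A_0,A_1$ and all $\theta$.
\end{proof}

\section{An inequality for the log-concave projection}\label{projection}

\subsection{A variation that preserves convexity}

A map $a:\R^n\to\R^n$ is \emph{monotone} if $\la a(p)-a(p'),p-p'\ra\ge0$ for all $p,p'$. The next proof uses the convex envelope method of Alvarez, Lasry and Lions \cite{ALL}.

\begin{proposition}\label{resolvent}
Let $a:\R^n\to\R^n$ be smooth, with $\|Da\|\le K$ and $\la Da\,\xi,\xi\ra\ge\theta|\xi|^2$ for some $K,\theta>0$. Let $G$ be convex and $L$-Lipschitz. For $0<s\le\theta/K^2$ there is a convex $L$-Lipschitz function $v_s$ such that
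\begin{equation}\label{pde}
v_s-s\dv a(\nabla v_s)=G
\end{equation}
in the sense of distributions. Along any sequence $s\to0$, $\nabla v_s\to\nabla G$ almost everywhere.
\end{proposition}

\begin{proof}
Let $\omega=e^{-|x|}$ and $\mathcal Av=v-s\dv a(\nabla v)$. We work in the weighted Sobolev space $H^1(\omega)$ and test against products $w\omega$, $w\in H^1(\omega)$. If $w=v_1-v_2$ or $w=(v_1-v_2)_+$, then
\begin{align*}
\la\mathcal Av_1-\mathcal Av_2,w\omega\ra
&\ge\int\bigl(w^2+s\theta|\nabla w|^2-sK|w||\nabla w|\bigr)\omega\\
&\ge\frac12\int\bigl(w^2+s\theta|\nabla w|^2\bigr)\omega .
\end{align*}
So $\mathcal A$ is a Lipschitz, strongly monotone operator from $H^1(\omega)$ to its dual. Consequently (\ref{pde}) has a unique solution for each right-hand side in $L^2(\omega)$, and the solution depends continuously on it. The choice $w=(v_1-v_2)_+$ gives the comparison principle: $\mathcal Av_1\le\mathcal Av_2$ implies $v_1\le v_2$. Since $\mathcal A$ commutes with translations and with addition of constants, comparison shows that $v_s$ is $L$-Lipschitz.

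By continuous dependence, it is enough to prove convexity of the solution $v$ with right-hand side $\widetilde G=G+\epsilon|x|^2$, $\epsilon>0$. Comparison with quadratic functions gives
$$
\tfrac\epsilon2|x|^2-c\le v\le2\epsilon|x|^2+c
$$
for some $c$. Thus $\dv a(\nabla v)$ is locally bounded. The De Giorgi--Nash theorem, applied to difference quotients, gives $v\in C^{1,\alpha}_{\rm loc}$. Schauder theory then gives $v\in C^2$ (see \cite[Chapter 8]{GT}).

Let $u\le v$ be the convex envelope of $v$. As $v$ is superlinear, every $z$ is a convex combination $z=\sum t_ix_i$, $t_i>0$, with $u(z)=\sum t_iv(x_i)$. If $p\in\partial u(z)$, each $x_i$ minimizes $v-\la p,\cdot\ra$. Hence $\nabla v(x_i)=p$, and the $x_i$ stay bounded when $z$ does. The inequality
$$
u(z+y)\le\sum t_iv(x_i+y)
$$
is an equality at $y=0$. It shows that $u\in C^{1,1}_{\rm loc}$ and that $D^2u(z)\le\sum t_iD^2v(x_i)$ for almost every $z$. At such points
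$$
\mathcal Au(z)=u(z)-s\tr\bigl(Da(p)D^2u(z)\bigr)\ge\sum t_i\widetilde G(x_i)\ge\widetilde G(z).
$$
The function $u$ is convex with quadratic growth, so it belongs to $H^1(\omega)$. By comparison $v\le u$, and therefore $v$ is convex.

Finally, $a(\nabla v_s)$ is bounded uniformly in $s$, so $v_s\to G$ in distributions. The Lipschitz bound makes the convergence locally uniform. For convex functions this implies convergence of the gradients almost everywhere.
\end{proof}

\subsection{The projection}

We now use the log-concave projection of D\"umbgen, Samworth and Schuhmacher \cite{DSS}, in a Lipschitz version whose properties we prove directly. Inequality (\ref{lions}) below is in the spirit of Lions' gradient inequality for the projection onto convex functions \cite{Lions}.

\begin{proposition}\label{proj}
Let $V$ be Lipschitz on $\R^n$, and let $\mu$ be the probability measure proportional to $e^{-V}1_B\,dx$. For every $\epsilon>0$ there is a Lipschitz convex function $G$ with $\int e^{-G}=1$ such that $b=\E_\mu[x\mid\nabla G]$ satisfies
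$$
\int\la x-b,\nabla V\ra\,d\mu\le\epsilon,\qquad
W_1(\mu,e^{-G})\le2\int|x-b|\,d\mu+\epsilon .
$$
\end{proposition}

\begin{proof}
Let $d=\operatorname{dist}(\cdot,B)$. For large $j$, put $W=V+jd+c_j$, where $c_j$ makes $q=e^{-W}$ a probability density. Let $\Lambda$ be the Lipschitz constant of $W$. We minimize
$$
J(G)=\int Gq+\int e^{-G}
$$
over convex $2\Lambda$-Lipschitz functions, which we call admissible. We have $J(G)\ge G(0)-c+c'e^{-G(0)}$ for some $c,c'>0$. Hence a minimizer $G$ exists, by the Arzel\`a--Ascoli theorem and Fatou's lemma. The function $\ell=e^{-G}$ is log-concave and integrable, so it decays exponentially. Differentiating $J$ along segments gives
\begin{equation}\label{EL}
\int(G'-G)(q-\ell)\ge0\qquad\text{for every admissible }G'.
\end{equation}

\emph{Step 1.} Let $k(x,p)$ be continuous, and convex and $1$-Lipschitz in $x$. With $G^*$ the Legendre conjugate, put
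\begin{equation}\label{Gs}
G_s(x)=\max_p\bigl(\la p,x\ra-G^*(p)+sk(x,p)\bigr).
\end{equation}
The domain of $G^*$ is bounded. If $G$ is differentiable at $x$, the maximizers tend to $\nabla G(x)$ as $s\downarrow0$. Hence $(G_s-G)/s\to k(x,\nabla G(x))$, and the quotients are dominated by a multiple of $1+|x|$. If $k$ depends only on $p$, then $G_s$ is admissible. Applying (\ref{EL}) to $\pm k$, we find that $\int\ell=1$ and that $\nabla G$ has the same law $\rho$ under $q$ and under $\ell$.

\emph{Step 2.} Take $G'=v_s$ from Proposition \ref{resolvent}. Integration by parts in (\ref{EL}) gives $\int\la a(\nabla v_s),q\nabla W-\ell\nabla G\ra\ge0$. Letting $s\to0$ and using Step 1, we get
\begin{equation}\label{lions}
\int\la a(\nabla G),\nabla W-\nabla G\ra\,q\ge0 .
\end{equation}
By mollifying and adding a small multiple of the identity, we extend (\ref{lions}) to every Lipschitz monotone map $a$.

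For $a(p)=(|p|-\Lambda)_+\,p/|p|$, the scalar product in (\ref{lions}) is at most $-(|\nabla G|-\Lambda)_+^2$. Therefore $G$ is $\Lambda$-Lipschitz. So $2G$ is admissible, and $\int Gq\ge\int G\ell$. Since $\la x,\nabla G\ra=G+G^*(\nabla G)$, Step 1 and integration by parts yield
\begin{equation}\label{dilation}
\int\la x,\nabla G\ra q\ge\int\la x,\nabla G\ra\ell=n=\int\la x,\nabla W\ra q .
\end{equation}

\emph{Step 3.} Let $b_j(p)=\E_q[x\mid\nabla G=p]$. We claim that (\ref{lions}) also holds for $a=b_j$. Take a Lipschitz map $\beta$, with constant $K$, that is close to $b_j$ in $L^1(\rho)$. For $\theta>0$, let $y(p)$ be the minimum point of
$$
x\mapsto G(x)-\la p,x\ra+\tfrac\theta2|x-\beta(p)|^2 .
$$
For $\rho$-almost every $p$, the point $b_j(p)$ lies in the face with slope $p$, so it minimizes $G-\la p,\cdot\ra$. It follows that $|y-\beta|\le|b_j-\beta|$.

Moreover, $p+\theta\beta(p)-\theta y(p)\in\partial G(y(p))$. Writing $\Delta$ for differences between two values of $p$, monotonicity of $\partial G$ gives
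$$
\la\Delta p,\Delta y\ra\ge\theta|\Delta y|^2-\theta K|\Delta p||\Delta y|\ge-\theta K^2|\Delta p|^2 .
$$
Thus $y$ is Lipschitz and $a(p)=y(p)+\theta K^2p$ is monotone. These maps approximate $b_j$ in $L^1(\rho)$ if we choose first $\beta$ and then $\theta$. The claim follows because $\nabla W-\nabla G$ is bounded.

From now on $b_j$ stands for $b_j(\nabla G(x))$. We subtract (\ref{lions}) from $\int\la x,\nabla W-\nabla G\ra q\le0$, which is (\ref{dilation}), and use $\int\la x-b_j,\nabla G\ra q=0$. This gives $\int\la x-b_j,\nabla W\ra q\le0$. By convexity of $d$ and Jensen's inequality,
$$
\int\la x-b_j,\nabla d\ra q\ge\int\bigl(d(x)-d(b_j)\bigr)q\ge0 .
$$
Hence
\begin{equation}\label{first}
\int\la x-b_j,\nabla V\ra q\le0 .
\end{equation}

\emph{Step 4.} Take $k(x,p)=|x-\beta(p)|$ in (\ref{Gs}). As $G$ is $\Lambda$-Lipschitz, $G_s$ is admissible for $s\le\Lambda$. Thus $\int|x-\beta(\nabla G)|\ell\le\int|x-\beta(\nabla G)|q$. The vector $\beta(\nabla G)$ has the same law under $q$ and $\ell$. Using the triangle inequality and letting $\beta\to b_j$, we obtain
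\begin{equation}\label{second}
W_1(q,\ell)\le2\int|x-b_j|\,q .
\end{equation}

It remains to replace $q$ by $\mu$, which is $q$ conditioned on $B$. Let $\kappa_j=\int_{B^c}(1+|x|)q$. Then $\kappa_j\to0$ and $W_1(q,\mu)\le\kappa_j$. Choose a version of $b$ that is a $B$-valued function of $\nabla G$. We have
$$
b_j-b=\E_q[(x-b)1_{B^c}\mid\nabla G],
$$
so $\int|b_j-b|q\le\kappa_j$. Also $\int_{B^c}|x-b|q\le\kappa_j$. For large $j$, the two assertions now follow from (\ref{first}) and (\ref{second}).
\end{proof}

\section{The K\"ahler--Einstein equation and the case of one function}\label{one}

Throughout this section $U$ is a smooth function on $\R^n$ whose derivatives of orders $1,2,3$ have operator norm at most $M$, where $M\ge1$. We assume that $R\ge0$ is continuous and that
\begin{equation}\label{defect}
e^{-\lambda U(x)-(1-\lambda)U(y)}\le(1+R(z))\,e^{-U(z)},\qquad z=\lambda x+(1-\lambda)y,
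\end{equation}
for all $x,y$.

Let $\omega(z)\ge0$ be the negative part of the smallest eigenvalue of $D^2U(z)$. Then
\begin{equation}\label{omega}
\omega^3\le CM^2R .
\end{equation}
Indeed, suppose $\omega(z)>0$ and let $e$ be a corresponding unit eigenvector. Apply (\ref{defect}) to $x=z+(1-\lambda)se$ and $y=z-\lambda se$. Taylor's formula gives $\lambda(1-\lambda)(\omega s^2/2-Ms^3/6)\le R(z)$, and we take $s=\omega/M$.

The Hessian of the solution in Theorem \ref{KE} is a nonnegative Stein kernel, as observed by Fathi \cite{Fathi}. For log-concave measures it was bounded by Klartag \cite{Kmoment}. Our measures are not log-concave, and we only bound averages of the Hessian over small balls. To do so we compare the transportation mapping with its translates, as in Kolesnikov's Sobolev estimates \cite{Kol}.

\begin{proposition}\label{star}
Let $0<t\le1$, and let $m$ be a log-concave probability measure supported in $B$. Let $\nu$ be the probability measure proportional to $e^{-U-t|x|^2/2}\,m$, with barycenter $b$. Then
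$$
\int\la x-b,\nabla U\ra\,d\nu\ge-\frac{CnM}{t}\Bigl(\int R\,d\nu\Bigr)^{1/3}.
$$
\end{proposition}

\begin{proof}
Convolve $m$ with a narrow Gaussian and restrict the result to $2B$. All integrands in the statement are continuous. So it suffices to treat a measure $m$ with a smooth positive log-concave density on $2B$. We identify $\nu$ with its density. If $\int R\,d\nu\ge1$, the claim follows from $|\nabla U|\le M$. Otherwise fix any $r\in(0,1]$ with $r^2\ge\int R\,d\nu$.

Let $\varphi$ be given by Theorem \ref{KE}, and put $\pi=e^{-\varphi}$ and $T=b+\nabla\varphi$. Then $|\nabla\varphi|\le4$. For each $v$, the map $T(\cdot+v)$ pushes $\pi(\cdot+v)$ forward to $\nu$. By (\ref{defect}) and log-concavity of $m$,
$$
e^{t\lambda(1-\lambda)|x-y|^2/2}\,\nu(x)^\lambda\nu(y)^{1-\lambda}\le(1+R(z))\,\nu(z),\qquad z=\lambda x+(1-\lambda)y.
$$
Write $\Delta_v(z)=T(z+v)-T(z)$. Proposition \ref{ppl} gives
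$$
\int\Bigl(1+\frac{t\lambda(1-\lambda)}2|\Delta_v|^2\Bigr)\,\pi^\lambda\,\pi(\cdot+v)^{1-\lambda}\le1+r^2 .
$$
Let $|v|\le r$. The ratio $\varrho=\pi(\cdot+v)/\pi$ lies in $[e^{-4r},e^{4r}]$, and $\int(\varrho-1)\pi=0$. We have both $\varrho^{1-\lambda}\ge1+(1-\lambda)(\varrho-1)-Cr^2$ and $\varrho^{1-\lambda}\ge e^{-4}$. Therefore
\begin{equation}\label{increment}
\int|\Delta_v|^2\pi\le\frac{Cr^2}{t}\qquad\text{for }|v|\le r .
\end{equation}

Let $\tau(z)$ be the average of $D^2\varphi$ over $z+rB$. It is a nonnegative symmetric matrix. If $\zeta$ is uniform on the unit sphere, the divergence theorem gives $\tau=\frac nr\E[\Delta_{r\zeta}\otimes\zeta]$. Hence, by (\ref{increment}),
\begin{equation}\label{tau}
\int(\tr\tau)^2\pi\le\frac{Cn^2}{t}.
\end{equation}

Let $Y=\nabla U\circ T$, and let $Y_r(z)$ be the average of $Y$ over $z+rB$. By (\ref{increment}), $\int|Y-Y_r|\pi\le CMr/\sqrt t$. The field $Y_r$ is bounded and Lipschitz, and $\pi$ decays exponentially. Integrating by parts, we get
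$$
\int\la x-b,\nabla U\ra\,d\nu=\int\la\nabla\varphi,Y\ra\pi\ge\int(\dv Y_r)\,\pi-\frac{CMr}{\sqrt t}.
$$
By the divergence theorem and Taylor's formula,
\begin{align*}
\dv Y_r(z)&=\frac nr\,\E\la Y(z+r\zeta)-Y(z),\zeta\ra\\
&\ge\tr\bigl(D^2U(T(z))\,\tau(z)\bigr)-\frac{nM}{r}\,\E|\Delta_{r\zeta}(z)|^2 .
\end{align*}
The trace is at least $-\omega(T(z))\tr\tau(z)$. By (\ref{omega}), $\|\omega\|_{L^2(\nu)}\le\|\omega\|_{L^3(\nu)}\le CMr^{2/3}$. Using (\ref{increment}), (\ref{tau}) and the Cauchy--Schwarz inequality, we conclude that
$$
\int\la x-b,\nabla U\ra\,d\nu\ge-\frac{CnMr^{2/3}}{\sqrt t}-\frac{CnMr}{t}\ge-\frac{CnM}{t}\,r^{2/3}.
$$
Now let $r^2$ decrease to $\int R\,d\nu$.
\end{proof}

\begin{theorem}\label{weak}
Let $\mu$ be the probability measure proportional to $e^{-U}1_B\,dx$, and suppose $\int R\,d\mu\le\delta$ with $\delta>0$. There is a Lipschitz convex function $G$ with $\int e^{-G}=1$ and
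$$
W_1(\mu,e^{-G})\le C(nM)^{1/4}\delta^{1/12}.
$$
\end{theorem}

\begin{proof}
Put $t=(nM)^{1/4}\delta^{1/12}$. If $t>1$, take $e^{-G}$ proportional to $e^{-n|x|}$. Otherwise let $\mu_t$ be the probability measure proportional to $e^{-t|x|^2/2}\mu$. Then $W_1(\mu,\mu_t)\le Ct$ and $\int R\,d\mu_t\le2\delta$.

Apply Proposition \ref{proj} with $\epsilon=t^3$ and a Lipschitz function $V$ equal to $U+t|x|^2/2$ on $B$. Since $\int\la x-b,x\ra d\mu_t=\int|x-b|^2d\mu_t$, we get
$$
t\int|x-b|^2d\mu_t\le t^3-\int\la x-b,\nabla U\ra\,d\mu_t .
$$
The conditional measure of $\mu_t$ given $\nabla G=p$ is proportional to $e^{-U-t|x|^2/2}m_p$. By Proposition \ref{conditional}, we may apply Proposition \ref{star} to it. Averaging over $p$ and using Jensen's inequality, we bound the right-hand side by
$$
t^3+\frac{CnM\delta^{1/3}}{t}\le Ct^3 .
$$
Hence $\int|x-b|\,d\mu_t\le Ct$, and Proposition \ref{proj} gives $W_1(\mu_t,e^{-G})\le Ct$.
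\end{proof}

\section{The case of two functions}\label{two}

\subsection{Closeness in the Kantorovich distance}

We first show that $f$ and $g$ are close up to a translation. The proof combines Theorem \ref{low} with the simultaneous cuts of Hadwiger and Ohmann \cite{HO}.

\begin{proposition}\label{cuts}
Let $(f,g,h)$ be a $\delta$-triple with $f,g$ supported in $[-1,1]^n$. There is $a\in\R^n$ such that, for every integer $k\ge1$,
$$
W_1(f,g(\cdot+a))\le Cn^2k\sqrt\delta+Cn2^{-k}.
$$
\end{proposition}

\begin{proof}
A \emph{cell} is a pair of boxes $\Gamma=(P,P')$ with $\int_Pf=\int_{P'}g=\alpha_\Gamma>0$. We start with $P=P'=[-1,1]^n$. At each step we choose a coordinate $i$, in cyclic order. In every cell we bisect $P$ by a hyperplane $x_i=c$, and cut $P'$ by a hyperplane $y_i=c'$ so that the masses of the left parts agree. Parts of zero mass are discarded. We make $nk$ steps.

In each generation the boxes $P''=\lambda P+(1-\lambda)P'$ have disjoint interiors. The functions $f1_P$, $g1_{P'}$, $h1_{P''}$, divided by $\alpha_\Gamma$, form a $\delta_\Gamma$-triple with
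$$
\delta_\Gamma=\frac1{\alpha_\Gamma}\int_{P''}h-1+\delta,\qquad\sum_\Gamma\alpha_\Gamma\delta_\Gamma\le2\delta .
$$
Thus the numbers $\epsilon_\Gamma=C_0\sqrt{\delta_\Gamma}$ satisfy $\sum\alpha_\Gamma\epsilon_\Gamma\le C\sqrt\delta$ in each generation.

Choose a final cell with probability $\alpha_\Gamma$. In it, draw $X$ and $Y$ from the normalized restrictions of $f$ and $g$. Then $X$ has density $f$ and $Y$ has density $g$. Let $\Gamma_j$ be the ancestor of the chosen cell in generation $j$, and put $N_j=\E[Y-X\mid\Gamma_j]$.

Condition on $\Gamma_j=\Gamma$, where $\Gamma$ is to be cut in coordinate $i$, and fix a coordinate $l$. We apply Theorem \ref{low} to the marginals on these one or two coordinates. It gives $(u_i,u_l)$ such that the laws of $(X_i+u_i,X_l+u_l)$ and $(Y_i,Y_l)$ differ by at most $\epsilon_\Gamma$ in total variation norm. We may assume $|u_i|,|u_l|\le2$, since otherwise the laws are disjoint and $u=0$ works too. It follows that
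$$
\E\bigl[(X_l+u_l)1_{X_i\le c}\bigr]=\E\bigl[Y_l1_{Y_i\le c+u_i}\bigr]+O(\epsilon_\Gamma).
$$
The events $\{Y_i\le c+u_i\}$ and $\{Y_i\le c'\}$ are nested, and their probabilities differ by at most $\epsilon_\Gamma$. So the integral of $Y_l-X_l-u_l$ over the left child of $\Gamma$ is $O(\epsilon_\Gamma)$. The same holds for the right child. Consequently $\E|(N_{j+1})_l-u_l|\le C\epsilon_\Gamma$, and hence $\E|(N_{j+1}-N_j)_l|\le C\epsilon_\Gamma$. Removing the conditioning and summing over $l$ and $j$, we find
$$
\E|N_{nk}-N_0|\le Cn^2k\sqrt\delta .
$$

Given a final cell $\Gamma$, we have $\E|X_l-\E X_l|\le2^{1-k}$. The one-dimensional comparison above then gives $\E|Y_l-\E Y_l|\le2^{1-k}+C\epsilon_\Gamma$. Thus, unconditionally,
$$
\E|Y-X-N_{nk}|\le Cn(2^{-k}+\sqrt\delta).
$$
The proposition follows with $a=N_0$, the difference of the barycenters.
\end{proof}

\subsection{Removing a convolution}

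\begin{proposition}\label{strong}
Let $(f,g,h)$ be a $\delta$-triple, and let $\ell$ be a probability density in $W^{1,1}(\R^n)$ with $\int|\nabla\ell|\le S$. If $\chi$ is the uniform probability density on $[-s,s]^n$, then
$$
\|f-\ell\|_1\le\|f*\chi-\ell\|_1+Cn\bigl(\sqrt\delta+\sqrt{sS}\bigr).
$$
The same holds for $g$.
\end{proposition}

\begin{proof}
Fix a coordinate direction and parametrize the parallel lines by $x'\in\R^{n-1}$. Let $\bar f,\bar g,\bar h$ be the integrals over these lines. Let $\epsilon(x')$ be the $L^1$ distance from $f(x',\cdot)/\bar f(x')$ to the log-concave probability densities. Theorem \ref{low} gives
$$
\bar h(\lambda x'+(1-\lambda)y')\ge\bigl(1+\epsilon(x')^2/C_0^2\bigr)\,\bar f(x')^\lambda\,\bar g(y')^{1-\lambda}.
$$
By the Pr\'ekopa--Leindler and Jensen inequalities,
$$
1+\delta\ge\Bigl(\int(1+\epsilon^2/C_0^2)^{1/\lambda}\bar f\Bigr)^\lambda\ge1+C_0^{-2}\int\epsilon^2\bar f .
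$$
Hence
\begin{equation}\label{lines}
\int\epsilon\bar f\le C_0\sqrt\delta .
\end{equation}

Next we prove an inequality on the line. Let $\phi$ be integrable and log-concave, let $\psi\ge0$ be integrable with $\psi\le H$, $H>0$, and let $\chi_1$ be uniform on $[-s,s]$. For $L\ge1$, put $\phi_1=\min(\phi,LH)$ and $\phi_2=\phi-\phi_1$. As $\phi_1$ is unimodal, $\|\phi_1*\chi_1-\phi_1\|_1\le2LHs$. The function $\phi_2*\chi_1$ vanishes outside an interval of length $\|\phi\|_1/(LH)+2s$. Therefore
$$
\int\min(\phi*\chi_1,\psi)\le\int\min(\phi,\psi)+4LHs+\|\phi\|_1/L .
$$
Since $|u-v|=u+v-2\min(u,v)$, this means
\begin{equation}\label{line}
\|\phi-\psi\|_1\le\|\phi*\chi_1-\psi\|_1+8LHs+2\|\phi\|_1/L .
\end{equation}
This is also true when $H=0$.

We may assume $sS\le1$, and we take $L=(sS)^{-1/2}$. Let $F_j$ be the convolution of $f$ with $\chi_1$ in each of the first $j$ variables. Every $F_j$ is the first member of a $\delta$-triple. On each line parallel to $e_j$, apply (\ref{line}) with $\psi=\ell$, $H=\int|\partial_j\ell|\,dx_j$, and a log-concave approximation $\phi$ of $F_{j-1}$ with the same mass. Integrating and using (\ref{lines}) for $F_{j-1}$, we get
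$$
\|F_{j-1}-\ell\|_1\le\|F_j-\ell\|_1+2C_0\sqrt\delta+10\sqrt{sS}.
$$
It remains to sum over $j$.
\end{proof}

\subsection{The stability theorem}

\begin{theorem}\label{main}
Let $(f,g,h)$ be a $\delta$-triple on $\R^n$, $0<\delta\le1$. There are a log-concave probability density $\ell$ and $a,a'\in\R^n$ with $\lambda a+(1-\lambda)a'=0$ such that
$$
\|f-\ell(\cdot-a)\|_1+\|g-\ell(\cdot-a')\|_1+\|h-\ell\|_1\le C\,n\,\delta^{1/1500}.
$$
\end{theorem}

\begin{proof}
Put $\eta=\delta^{1/1500}$ and $\epsilon=C_0\sqrt\delta=C_0\eta^{750}$. The left-hand side never exceeds $7$. We may therefore assume $\eta\le1/(C_1n)$, with $C_1=C_1(\lambda)$ as large as needed. Every factor $Cn$ below is then at most $\eta^{-1}$.

The statement is invariant under a common linear change of variables, with the densities renormalized. We may also translate $f$ and $g$ separately, if $h$ is translated accordingly.

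\medskip
\emph{Step 1: choice of position.} Let $X$ have density $f$. By the centerpoint theorem \cite{Rado}, after a translation every closed half-space containing $0$ has probability at least $1/(n+1)$. The set
$$
\Theta=\{\theta\in\R^n:\ \PP(|\la X,\theta\ra|>1)\le4\epsilon\}
$$
contains a neighborhood of $0$. It is bounded because $X$ has a density. Choose $\theta_1,\dots,\theta_n\in\Theta$ whose determinant is, in absolute value, at least half of the supremum over all such choices. Change coordinates so that $\theta_i=2\sqrt n\,e_i$. Then $\Theta\subset4nB$ by Cramer's rule, and
$$
\PP(X\notin Q)\le4n\epsilon,\qquad Q=\Bigl[-\frac1{2\sqrt n},\frac1{2\sqrt n}\Bigr]^n\subset\frac12B .
$$

Let $\theta$ be a unit vector. By Theorem \ref{low}, the density of $\la X,\theta\ra$ is within $\epsilon$ in $L^1$ of the density of a log-concave variable $\xi$. Let $\xi$ have mean $m$ and standard deviation $s_0$. By \cite[Lemmas 5.5 and 5.7]{LV}, its density is at most $1/s_0$, and $\PP(|\xi-m|\ge us_0)\le e^{1-u}$.

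Each of the events $\xi\ge0$, $\xi\le0$ and $|\xi|>1/(5n)$ has probability at least $\epsilon$. For the last one we use $5n\theta\notin\Theta$. Hence both $|m|$ and $1/(5n)-|m|$ are at most $s_0\log(e/\epsilon)$. So $1/s_0\le10n\log(e/\epsilon)\le\eta^{-2}$, and
\begin{equation}\label{depth}
\PP(\la X,\theta\ra\ge2\eta^4)\ge\frac1{n+1}-\epsilon-2\eta^2\ge\frac1{3n}.
\end{equation}

\medskip
\emph{Step 2: comparison of $f$ and $g$.} By Theorem \ref{low}, we can translate $g$ so that each coordinate marginal is within $\epsilon$ of that of $f$. Then $\int_{Q^c}g\le5n\epsilon$. Let $f_1,g_1$ be the normalized restrictions of $f,g$ to $Q$, and let $h_1=h/(1-5n\epsilon)$. These functions form an $\eta^{748}$-triple, and
\begin{equation}\label{trunc}
\|f-f_1\|_1,\ \|g-g_1\|_1\le10n\epsilon .
\end{equation}
Apply Proposition \ref{cuts} with $k=\lceil1/\eta\rceil$. After a further translation of $g,g_1$, and correspondingly of $h,h_1$, we have
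\begin{equation}\label{fg}
W_1(f_1,g_1)\le\eta^{370}.
\end{equation}

\medskip
\emph{Step 3: a log-concave approximation.} Let $\sigma=\eta^{16}$, and let $\kappa$ be the probability density proportional to $\exp(-\sqrt{1+|x/\sigma|^2})$. It is log-concave, and
$$
\int|x|\kappa\le Cn\sigma,\qquad\|D^j\kappa\|\le C\sigma^{-j}\kappa\quad(j=1,2,3).
$$
Put
$$
F=\min(f_1*\kappa,\ g_1*\kappa)*\kappa,\qquad H=h_1*\kappa*\kappa .
$$
Convolution with $\kappa$ preserves (\ref{PL}), so $F(x)^\lambda F(y)^{1-\lambda}\le H(\lambda x+(1-\lambda)y)$. Thus $U=-\log F$ and $R=H/F-1$ satisfy (\ref{defect}). Since $\|D^jF\|\le C\sigma^{-j}F$, we may take $M=C\sigma^{-3}$.

By (\ref{fg}), $\|f_1*\kappa-g_1*\kappa\|_1\le C\eta^{354}$. Hence $\int F\ge1-C\eta^{354}$ and $\int(H-F)\le C\eta^{354}$. Moreover, $F\le f_1*\kappa*\kappa$, and the latter density has mass at most $Cn\sigma$ outside $B$. So $\int_BF\ge1-Cn\sigma$.

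Let $\mu$ be the probability measure proportional to $F1_B\,dx$. It follows that $\int R\,d\mu\le\eta^{352}$, and that $\mu$ is within $Cn\sigma$ of $f_1*\kappa*\kappa$ in total variation. Both $\mu$ and $f_1$ are supported in $B$, so their distance can be tested on $1$-Lipschitz functions bounded by $1$. This gives $W_1(\mu,f_1)\le Cn\sigma\le\eta^{15}$.

Theorem \ref{weak} provides a log-concave density $\ell=e^{-G}$ with
$$
W_1(\mu,\ell)\le C(n\eta^{-48})^{1/4}\eta^{352/12}\le\eta^{16}.
$$
Altogether,
\begin{equation}\label{close}
W_1(f_1,\ell),\ W_1(g_1,\ell)\le\eta^{14}.
\end{equation}

\medskip
\emph{Step 4: the variation of $\ell$.} By (\ref{depth}), (\ref{trunc}) and (\ref{close}), every half-space $\{\la x,\theta\ra\ge\eta^4\}$ with $|\theta|=1$ has $\ell$-measure at least $1/(4n)$. If $|v|\le\eta^4$, then by convexity $\{G\ge G(v)\}$ contains such a half-space.

Let $G$ attain its minimum at $x_0$. The inequality $2G((x+x_0)/2)\le G(x)+G(x_0)$ gives $\int e^{-(G+G(x_0))/2}\le2^n$. Therefore $\{G\ge G(x_0)+u\}$ has $\ell$-measure at most $2^ne^{-u/2}$. We conclude that $G(v)\le\min G+Cn$ for $|v|\le\eta^4$.

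Now $\la\nabla G(x),v\ra\le G(v)-G(x)+\la\nabla G(x),x\ra$. Maximizing over $v$ gives $\eta^4|\nabla G|\le Cn+\la x,\nabla G\ra$. Integration against $\ell$ yields
$$
\int|\nabla\ell|\le Cn\eta^{-4}\le\eta^{-5}.
$$

\medskip
\emph{Step 5: the $L^1$ distance.} Let $\chi$ be uniform on $[-s,s]^n$, where $s=\eta^{11}$. Then $\|\chi(\cdot+v)-\chi\|_1\le\sqrt n\,|v|/s$. By (\ref{trunc}), (\ref{close}) and Step 4,
$$
\|f*\chi-\ell\|_1\le10n\epsilon+\sqrt n\,\eta^{14}/s+\sqrt n\,s\,\eta^{-5}\le Cn\eta^3 .
$$
Proposition \ref{strong} gives $\|f-\ell\|_1\le Cn\eta^3\le\eta^2$. In the same way $\|g-\ell\|_1\le\eta^2$. Finally, $h\ge\min(f,g)$, so
$$
\|h-\ell\|_1=\int(h-\ell)+2\int(\ell-h)_+\le\delta+4\eta^2 .
$$
The three distances add up to at most $\eta$. We finish by undoing the changes of variables and translating $\ell$ together with $h$.
\end{proof}

\section{Stability for sets and for many functions}\label{sets}

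\begin{corollary}\label{BM}
Let $A,A'\subset\R^n$ be Borel sets with $|A|=|A'|=1$ and $|\lambda A+(1-\lambda)A'|\le1+\delta$, $0<\delta\le1$. There are a convex set $K$ and $a,a'\in\R^n$ such that
$$
|A\triangle(K+a)|+|A'\triangle(K+a')|\le C\,n\,\delta^{1/1500}.
$$
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to $1_A$, $1_{A'}$ and the indicator of a Borel set that contains $\lambda A+(1-\lambda)A'$ and has the same measure. The set $K=\{\ell>1/2\}$ is convex. On $A\triangle(K+a)$ we have $|1_A-\ell(\cdot-a)|\ge1/2$, and similarly for $A'$.
\end{proof}

\begin{corollary}
Let $f_1,\dots,f_k$, $k\ge2$, be probability densities on $\R^n$, and let $\lambda_i>0$ with $\sum\lambda_i=1$. Suppose $h(\sum\lambda_ix_i)\ge\prod f_i(x_i)^{\lambda_i}$ for all $x_i$, and $\int h\le1+\delta$, $0<\delta\le1$. There are a log-concave probability density $\ell$ and vectors $a_i$ such that
$$
\|h-\ell\|_1+\max_i\|f_i-\ell(\cdot-a_i)\|_1\le C(\lambda_1,\dots,\lambda_k)\,n\,\delta^{1/1500}.
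$$
\end{corollary}

\begin{proof}
Fix $i$. The sup-convolution of the other functions, with weights $\lambda_j/(1-\lambda_i)$, is Lebesgue measurable and has integral at least $1$. So it dominates a Borel probability density $g_i$, and $(f_i,g_i,h)$ is a $\delta$-triple for the weight $\lambda_i$. Theorem \ref{main} gives a log-concave density $\ell_i$ close to $h$ and to a translate of $f_i$. Take $\ell=\ell_1$ and use the triangle inequality.
\end{proof}

\begin{remark}\label{examples}
Let $\lambda=1/2$.

(i) Some power of $n$ is necessary, already for boxes (compare \cite{Har}). Let $n$ be even and $0<\varepsilon\le1$. Let $A$ have $n/2$ sides of length $e^{\varepsilon/n}$ and $n/2$ sides of length $e^{-\varepsilon/n}$, and let $A'$ have these lengths interchanged. Then
$$
|(A+A')/2|=\cosh^n(\varepsilon/n)\le1+\varepsilon^2/n,
$$
while $|A\triangle(A'+x)|\ge2(1-e^{-\varepsilon})\ge\varepsilon$ for every $x$.

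(ii) The set $K$ cannot be replaced by the convex hull. If $A$ is a ball together with one distant point, then $|(A+A)/2|\le(1+2^{-n})|A|$, but the convex hull of $A$ can be arbitrarily large.

(iii) We do not know whether the optimal rate $\sqrt\delta$ holds with a constant polynomial in $n$. By (i), such a constant would be at least of order $\sqrt n$.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{AC} M. Agueh, G. Carlier, Barycenters in the Wasserstein space, SIAM J. Math. Anal. 43 (2011).

\bibitem{ALL} O. Alvarez, J.-M. Lasry, P.-L. Lions, Convex viscosity solutions and state constraints, J. Math. Pures Appl. 76 (1997).

\bibitem{Barthe} F. Barthe, On a reverse form of the Brascamp--Lieb inequality, Invent. Math. 134 (1998).

\bibitem{BB} R. Berman, B. Berndtsson, Real Monge--Amp\`ere equations and K\"ahler--Ricci solitons on toric log Fano varieties, Ann. Fac. Sci. Toulouse Math. 22 (2013).

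\bibitem{BD} K. B\"or\"oczky, A. De, Stability of the Pr\'ekopa--Leindler inequality for log-concave functions, Adv. Math. 386 (2021).

\bibitem{BFR} K. B\"or\"oczky, A. Figalli, J. Ramos, A quantitative stability result for the Pr\'ekopa--Leindler inequality for arbitrary measurable functions, Ann. Inst. H. Poincar\'e C 41 (2024).

\bibitem{CD} L. Caravenna, S. Daneri, The disintegration of the Lebesgue measure on the faces of a convex function, J. Funct. Anal. 258 (2010).

\bibitem{Christ} M. Christ, Near equality in the Brunn--Minkowski inequality, preprint, 2012.

\bibitem{Ciosmak} K. Ciosmak, Leaves decompositions in Euclidean spaces and optimal transport of vector measures, arXiv:1905.02182.

\bibitem{CK} D. Cordero-Erausquin, B. Klartag, Moment measures, J. Funct. Anal. 268 (2015).

\bibitem{DSS} L. D\"umbgen, R. Samworth, D. Schuhmacher, Approximation by log-concave distributions, with applications to regression, Ann. Statist. 39 (2011).

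\bibitem{EK} R. Eldan, B. Klartag, Dimensionality and the stability of the Brunn--Minkowski inequality, Ann. Sc. Norm. Super. Pisa 13 (2014).

\bibitem{Fathi} M. Fathi, Stein kernels and moment maps, Ann. Probab. 47 (2019).

\bibitem{FHT1} A. Figalli, P. van Hintum, M. Tiba, Sharp quantitative stability of the Brunn--Minkowski inequality, arXiv:2310.20643.

\bibitem{FHT2} A. Figalli, P. van Hintum, M. Tiba, Sharp quantitative stability for the Pr\'ekopa--Leindler and Borell--Brascamp--Lieb inequalities, arXiv:2501.04656.

\bibitem{FJ} A. Figalli, D. Jerison, Quantitative stability for the Brunn--Minkowski inequality, Adv. Math. 314 (2017).

\bibitem{FMP} A. Figalli, F. Maggi, A. Pratelli, A mass transportation approach to quantitative isoperimetric inequalities, Invent. Math. 182 (2010).

\bibitem{GT} D. Gilbarg, N. Trudinger, Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, 1983.

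\bibitem{HO} H. Hadwiger, D. Ohmann, Brunn-Minkowskischer Satz und Isoperimetrie, Math. Z. 66 (1956).

\bibitem{Har} D. Harutyunyan, Quantitative anisotropic isoperimetric and Brunn--Minkowski inequalities for convex sets with improved defect estimates, ESAIM Control Optim. Calc. Var. 24 (2018).

\bibitem{HST} P. van Hintum, H. Spink, M. Tiba, Sharp stability of Brunn--Minkowski for homothetic regions, J. Eur. Math. Soc. 24 (2022).

\bibitem{Kmoment} B. Klartag, Logarithmically-concave moment measures I, Lecture Notes in Math. 2116, Springer, 2014.

\bibitem{Kneedle} B. Klartag, Needle decompositions in Riemannian geometry, Mem. Amer. Math. Soc. 249 (2017).

\bibitem{Kol} A. Kolesnikov, On Sobolev regularity of mass transport and transportation inequalities, Theory Probab. Appl. 57 (2013).

\bibitem{KM} A. Kolesnikov, E. Milman, Local $L^p$-Brunn--Minkowski inequalities for $p<1$, Mem. Amer. Math. Soc. 277 (2022).

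\bibitem{KW} A. Kolesnikov, E. Werner, Blaschke--Santal\'o inequality for many functions and geodesic barycenters of measures, Adv. Math. 396 (2022).

\bibitem{Lions} P.-L. Lions, Identification du c\^one dual des fonctions convexes et applications, C. R. Acad. Sci. Paris S\'er. I 326 (1998).

\bibitem{LV} L. Lov\'asz, S. Vempala, The geometry of logconcave functions and sampling algorithms, Random Structures Algorithms 30 (2007).

\bibitem{McCann} R. McCann, A convexity principle for interacting gases, Adv. Math. 128 (1997).

\bibitem{Rado} R. Rado, A theorem on general measure, J. London Math. Soc. 21 (1946).

\bibitem{Segal} A. Segal, Remark on stability of Brunn--Minkowski and isoperimetric inequalities for convex bodies, Lecture Notes in Math. 2050, Springer, 2012.

\bibitem{Villani} C. Villani, Topics in Optimal Transportation, Amer. Math. Soc., 2003.

\end{thebibliography}

\end{document}
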